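\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\theoremstyle{change}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{nothing}[lemma]{}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\hfill$\square$\bigskip}
\newcommand{\calO}{\mathcal O}
\newcommand{\calA}{\mathcal A}
\newcommand{\calK}{\mathcal K}
\newcommand{\calY}{\mathcal Y}
\newcommand{\Mbar}{\overline M}
\newcommand{\Ybar}{\bar Y}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}

\title{$p$-permutation equivalences for groups with elementary abelian Sylow subgroups\footnote{{\bf MR Subject Classification:} 20C20, 20C15, 14H30. {\bf Keywords:} Brou\'e's conjecture, $p$-permutation equivalences, isotypies, trivial source ring, Galois covers}}
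\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Let $p$ be any prime and let $G$ be a finite group with an elementary abelian Sylow $p$-subgroup $D$. We prove that every block of $G$ of maximal defect, in particular the principal block, is $p$-permutation equivalent to its Brauer correspondent. The equivalence is assembled, as a coherent tuple of characters, from isometries that are compatible with centralizers of $p$-elements, automorphisms and Clifford theory. We construct these isometries uniformly, from a deformation of the class algebra of $N_G(D)$ that counts $G$-covers of the projective line according to their reduction modulo $p$.
\end{abstract}

\section{Introduction}

Let $p$ be a prime and let $(K,\calO,F)$ be a $p$-modular system that is large enough for the groups considered. Brou\'e's conjecture compares a block with abelian defect groups with its Brauer correspondent. It comes in three strengths, each implying the next: the two blocks should be splendidly Rickard equivalent \cite{Ri}, $p$-permutation equivalent \cite{BX,BP}, and isotypic \cite{Br}. A {\em $p$-permutation equivalence} between sums of blocks $A$ and $B$ is a virtual $p$-permutation $(A,B)$-bimodule $\gamma$ with twisted diagonal vertices such that $\gamma\cdot_B\gamma^\circ=[A]$ and $\gamma^\circ\cdot_A\gamma=[B]$. Isotypic blocks need not be $p$-permutation equivalent, see \cite{Mc2}.

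\smallskip
Boltje and Carman \cite{BC} identified virtual $p$-permutation modules with {\em coherent} tuples of characters, with a view to studying such equivalences. Their theorem turns the $p$-permutation form of the conjecture into the problem of finding sufficiently compatible isometries, see also \cite{Mc1}. We solve this problem when the defect group is an elementary abelian Sylow subgroup.

\smallskip
From now on $G$ is a finite group with an elementary abelian Sylow $p$-subgroup $D$. We set $H:=N_G(D)$ and write $b=b_G$ for the sum of the block idempotents of $\calO G$ with defect group $D$.

\bigskip\noindent
{\bf Theorem A}\quad{\it There is a $p$-permutation equivalence between $\calO Gb$ and $\calO H$ that is invariant under all automorphisms of $G$ stabilizing $D$. It is a sum of $p$-permutation equivalences between the blocks of $\calO Gb$ and their Brauer correspondents.}

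\bigskip
Earlier results concern particular defect groups or particular families of groups. Derived equivalences are known, for instance, for cyclic defect groups \cite{Ro}, principal $2$-blocks \cite{CrR}, principal blocks with defect group $C_3\times C_3$ \cite{KK}, and symmetric groups \cite{ChR}. Isotypies were constructed for principal $2$-blocks in \cite{FH} and for unipotent blocks at large primes in \cite{BMM}. Theorem~A has no restriction on the prime, the rank of $D$, the inertial quotient or the composition factors of $G$.

\smallskip
Theorem~A is deduced in Section~\ref{sec A} from the theorem of Boltje and Carman and the following result, which is proved in Section~\ref{sec B}.

\bigskip\noindent
{\bf Theorem B}\quad{\it One can choose linear isomorphisms $I_G\colon\CF(H)\to\CF(G,b)$, simultaneously for all pairs $(G,D)$ as above, with the following properties.

\smallskip
{\rm (a)} $I_G$ maps $\Irr(H)$ onto $\Irr(G,b)$ up to signs. It is the identity if $G=H$.

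\smallskip
{\rm (b)} $I_G$ commutes with multiplication by the characteristic function of any $p$-section. For $u\in D$ and every $p'$-element $s\in C_G(u)$ one has
\[ I_G(f)(us)=I_{C_G(u)}(\res^H_{C_H(u)}f)(us)\,.\]

{\rm (c)} If $\phi\colon G'\to G$ is a homomorphism with $\phi(D')=D$ that maps $O^{p'}(G')$ isomorphically onto $O^{p'}(G)$, then $I_{G'}(f\circ\phi)=I_G(f)\circ\phi$.

\smallskip
{\rm (d)} $I_G$ commutes with multiplication by class functions of $G/O^{p'}(G)$.}

\bigskip
The idea is the following. The structure constants of the class algebra of $G$ count $G$-covers of the line. We impose conditions that make $D$ the inertia group of the reduction of a cover modulo $p$. The cover then comes from $H$ away from finitely many {\em bad points}. Giving a cover with $k$ bad points the weight $w^k$ produces a family of algebras that belongs to $H$ at $w=0$ and to $b$ at $w=1$. The positions of the bad points define a connection on this family for which the primitive idempotents are horizontal, and $I_G$ is the parallel transport from $0$ to $1$.

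\smallskip
Describing a reduction by logarithmic differential forms goes back to Raynaud \cite{Ra} and Wewers \cite{We}. Two ideas come from OpenAI's proof of Alperin's weight conjecture \cite{OA}, which in turn credits Chen \cite{Ch}. One is to let the number of branch points tend to zero $p$-adically. The other is to bound Galois orbits by the differentials lost in an inseparable extension. No result of \cite{OA} is used. Our deformation was also guided by an analogy with wall-crossing for quasimaps \cite{CK}. The classification of finite simple groups enters only through the equality $|\Irr(G,b)|=|\Irr(H)|$, which we take from \cite{CS,KM}.

\smallskip
We do not prove the whole conjecture. We obtain no derived equivalences, and we treat neither blocks of non-maximal defect nor defect groups of exponent larger than $p$. Section~\ref{sec ex} records two consequences of Theorem~A.

\bigskip
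{\bf Notation}\quad $\CF(G)$ is the space of $\bar\QQ_p$-valued class functions and $\CF(G,b)$ is the span of $\Irr(G,b)$. We identify $f\in\CF(G)$ with the central element $\sum_gf(g^{-1})g$ and use the bilinear form $\langle f,f'\rangle_G=|G|^{-1}\sum_gf(g)f'(g^{-1})$. We set $E:=H/C_G(D)$, a $p'$-group, and $\FF:=\bar\FF_p$. We assume $D\ne1$, as otherwise there is nothing to prove.

\section{Preliminaries}

\begin{nothing}\label{setup}
(a) Let $\Lambda$ be a finite extension of the Witt ring of $\FF$, enlarged whenever necessary. Let $\Mbar$ be the moduli scheme over $\Lambda$ of stable curves of genus $0$ with a given finite set of marked points. Let $\Omega$ be an algebraic closure of its function field and $X$ the generic pointed line over $\Omega$. A {\em cover} is a $G$-cover $Y\to X$, possibly disconnected, that is unramified outside the marked points. The points above these are also called marked. We fix roots of unity, so that each marked point of $Y$ has a {\em monodromy} in $G$. Covers are always counted with weight $1/|\mathrm{Aut}(Y)|$. By Riemann's existence theorem this amounts to counting tuples in $G$ with product $1$ and dividing by $|G|$.

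\smallskip
(b) Let $v$ be a valuation of $\Omega$, of any rank, extending that of $\Lambda$, and let $\kappa$ be its residue field. A {\em model} of $X$ is a semistable model obtained from the stable pointed model by contracting components. Each component can thus be viewed as a smooth model. A point of the special fibre is {\em marked} if it is the reduction of a marked point.

The stable pointed model $\calY$ of $Y$ maps to every model of $X$. A {\em sheet} is a component of $\calY_\kappa$ that this map does not contract. Its inertia group is a $p$-group, because $\Omega$ is algebraically closed. The {\em local group} $J_z$ of a closed point $z$ of the special fibre is the stabilizer of a connected component of the preimage of $z$ in $\calY_\kappa$. If $v$ has rank one, it is the monodromy group of $Y$ over the formal fibre of $z$. We call $z$ {\em bad} if $J_z$ has no normal Sylow $p$-subgroup.

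\smallskip
(c) Let $P$ be a smooth model with coordinate $x$. Choose a sheet, with inertia group $Q$, belonging to a component $Y_0$ of $Y$. Then $Y_0/Q$ is unramified over $P$ along this sheet, and there it reduces to a Galois cover $\Ybar\to P_\kappa$. For a character $\lambda$ of $Q$ choose a $\lambda$-eigenfunction on $Y_0$ whose $p$-th power $U_\lambda$ is a unit along the sheet. Let $\theta_\lambda\in\kappa(\Ybar)$ be the reduction of $U_\lambda^{-1}\,dU_\lambda/dx$. It does not depend on the choice of the eigenfunction.

We call $P$ {\em multiplicative} if $Q$ is a Sylow subgroup and $\theta_\lambda\ne0$ for all $\lambda\ne1$. In that case we choose the sheet so that $Q=D$. The Galois group $\Gamma\le H/D$ of $\Ybar$ is then a $p'$-group, and
\[ \Theta:=\prod_{\lambda\ne1}\theta_\lambda\ \in\ \kappa(x)^\times\,.\]
Orders of vanishing above $z$ are normalized by $\ord(x-z)=1$. At a point of $\Ybar$ above $z$, the function $(x-z)\theta_\lambda$ takes a value $r_\lambda\in\FF_p$ that is additive in $\lambda$. The element $u\in D$ with $\lambda(u)=\zeta_p^{r_\lambda}$ for all $\lambda$ is the {\em residue} at that point.

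The {\em reduction data} of a multiplicative $P$ are $\Theta$, the residues, and the $G$-sets of connected components of the preimages in $\calY_\kappa$ of the points and open subsets of $P_\kappa$, with their incidences and the marked points they contain.

\smallskip
(d) Let $S$ be the normalization of $\Mbar$ in a large finite Galois extension over which all covers are defined. Everything in (b) and (c) is read off from the stable models and the reductions of finitely many rational functions. By stable reduction and blowing up, there is therefore a proper birational map $S'\to S$ such that all of it depends only on the centre of $v$ on $S'$. In particular, a statement about these data holds for all $v$ once it holds in rank one.

\smallskip
(e) Suppose that $v$ refines a valuation of residue characteristic $0$ at which $X$ becomes a nodal curve. Then covers of $X$ correspond to covers of the components glued at the nodes, as in van Kampen's theorem. The reduction data can be computed from these covers. We say that $v$ {\em opens} those nodes {\em in characteristic $0$}.
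\end{nothing}

\begin{nothing}\label{radii}
We use the following facts from \cite[Theorems 11.3.2, 12.4.1, 12.4.2 and 9.6.1]{Ke}. Let $N$ be a differential module on the open unit disc, possibly punctured at $0$. Let $R_1\le R_2\le\cdots\le e^{-r}$ be its subsidiary generic radii of convergence on $|x|=e^{-r}$. Set $f_i(r):=-\log R_i$ and $S_i:=f_1+\cdots+f_i$.

\smallskip
(i) $S_i$ is convex and piecewise affine. On the unpunctured disc it is non-increasing wherever $f_i(r)>r$.

\smallskip
(ii) If $S_i$ is affine and $f_i>f_{i+1}$ on an interval, then the first $i$ radii split off as a direct summand over the corresponding open annulus. If the disc is unpunctured, $S_i$ is constant near $r$ and $f_i(r)>f_{i+1}(r)$, then they split off over $|x|<e^{-r}$.

\smallskip
(iii) On the unpunctured disc, $f_1(r)=r$ implies that $N$ is trivial on $|x|<e^{-r}$.

\smallskip
A module of rank one with connection $d/dx-a$ has radius $|p|^{1/(p-1)}/|a|$ if $|a|>e^r$, and radius at least $|p|^{1/(p-1)}e^{-r}$ otherwise. The numbers $f_i(r)-r$ can be computed after an unramified or a tame Kummer extension.
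\end{nothing}

\begin{lemma}\label{local}
Let $P$ be multiplicative and let $z\in P_\kappa$.

\smallskip
{\rm (a)} If $z$ is unmarked, then no $\theta_\lambda$ has a pole above $z$. If moreover $\Theta(z)\ne0$, then $J_z=D$. The same holds for any smooth curve over a rank one valuation ring, with $x$ an \'etale coordinate at $z$.

\smallskip
{\rm (b)} Suppose that exactly one marked point reduces to $z$, with monodromy $g\in J_z$. Then $g_p$ is central in $J_z$, and it is the residue at the corresponding points above $z$.
\end{lemma}

\begin{proof}
We may assume that $v$ has rank one and $z=0$. Let $N$ be the direct image of the structure sheaf of $Y$ on the residue disc, and set $\delta:=-\log|p|^{p/(p-1)}$. By the Kummer description in \ref{setup}(c), applied to each circle, $f_i(r)\le r+\delta$ for all $i$ and $r$. Near the boundary of the disc, $N$ splits over a tame cover into modules of rank one indexed by the characters of $D$, each occurring $|G:D|$ times. For small $r$, the trivial character contributes $f(r)=r$, and $\lambda\ne1$ contributes
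\[ f(r)=\delta-r\cdot\ord(\theta_\lambda)\,.\]

(a) The first claim is \ref{radii}(i) for $i=1$. If $\Theta(0)\ne0$, then $S_i$ is constant near the boundary for $i=|G|-|G:D|$. By (ii) and (iii), $N$ has at least $|G:D|$ independent horizontal sections on every slightly smaller disc. So the cover has at least $|G:D|$ components there. Since $J_z$ contains $D$, it equals $D$.

\smallskip
(b) Let $u$ be the residue. The convex function $S_i(r)-ir$ is bounded by $i\delta$, so it is constant if it attains this value. Hence the number of $i$ with $f_i(r)=r+\delta$ is independent of $r$. It is $|G|-|G:\langle u\rangle|$ for small $r$ and $|G|-|G:\langle g_p\rangle|$ for large $r$. We may therefore assume that $u$ and $g_p$ both have order $p$.

By (ii), the remaining radii belong to a submodule defined on the whole punctured disc. It consists of the $u$-invariant functions near the boundary and of the $g_p$-invariant functions near $0$. Submodules are stable under monodromy, so $\langle u\rangle=\langle g_p\rangle$ is normal in $J_z$. The action of $J_z$ on this subgroup defines a $p'$-cover of the punctured disc, whose group is generated by $g$. So the action is trivial. By transfer there is a retraction $J_z\to\langle u\rangle$. The resulting Kummer cover has the same class on every circle, which gives $u=g_p$.
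\end{proof}

\begin{lemma}\label{finite}
Let $\kappa_0\subseteq\kappa$ be algebraically closed fields of characteristic $p$. Let $\Theta\in\kappa(x)$ be a product of logarithmic derivatives of functions on a Galois $p'$-cover of the line. If the finite poles of $\Theta$ lie in $\kappa_0$, then $\Theta\in\kappa_0(x)$.
\end{lemma}

\begin{proof}
Take a valuation of $\kappa$ that is trivial on $\kappa_0$. Its Gauss extension is unramified in the cover. So $d/dx$ preserves the valuation rings above it, every function is a constant times a unit, and $\Theta$ is integral. Thus the coefficients of the numerator of $\Theta$, taken over a monic denominator, lie in every valuation ring of $\kappa$ that contains $\kappa_0$. They therefore lie in $\kappa_0$.
\end{proof}

\begin{lemma}\label{special}
Let $v'$ be a refinement of $v$, and fix a model for $v'$.

\smallskip
{\rm (a)} A smooth model that is multiplicative for $v'$ is multiplicative for $v$, and $\Theta$ specializes to $\Theta$.

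\smallskip
{\rm (b)} If all components are multiplicative for $v'$, then the bad points for $v'$ are exactly the specializations of the bad points for $v$.

\smallskip
{\rm (c)} Let $P$ be a smooth model that is multiplicative for $v$. Suppose that the marked points of $P_\kappa$ are defined over an algebraically closed subfield $\kappa_0$ on which $v'$ is trivial. Then $\Theta\in\kappa_0(x)$, and $P$ is multiplicative for $v'$ with the same reduction data.
\end{lemma}

\begin{proof}
(a) For $\lambda\ne1$, the function $U_\lambda^{-1}dU_\lambda/dx$ is a unit for $v'$, hence for $v$. It would not be a unit if $\lambda$ were trivial on the inertia group for $v$.

\smallskip
(b) Restrict $\calY$ to the valuation ring of $\kappa$ induced by $v'$, and pull it back to the henselization of the model at a point $z$. By proper base change, its connected components correspond to those of the fibre above $z$. It is flat with reduced special fibre, so idempotents extend from its generic fibre. Hence each component has connected generic fibre. In that generic fibre the sheets are linked through the fibres above points that specialize to $z$. A point is bad exactly if it links sheets with different inertia groups, and (b) follows.

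\smallskip
(c) Lemmas \ref{local}(a) and \ref{finite} give $\Theta\in\kappa_0(x)$, so $\Theta$ has nonzero reduction. The marked points and the points with $J_z\ne D$ are defined over $\kappa_0$, so they stay distinct. Hence the $p'$-cover $\Ybar$ has good reduction. By the proof of (b), no new links between sheets arise.
\end{proof}

\begin{lemma}\label{rigid}
Let $T$ be a connected scheme of finite type over an algebraically closed field $\kappa_0$ of characteristic $p$, with a morphism to $S$. Let $P$ be a smooth model whose marked points are constant along $T$. Then multiplicativity of $P$, and the reduction data in the multiplicative case, are the same for all valuations centred on $T$. So is badness of a node between two such multiplicative components.

In particular, all of these depend only on the centre of $v$ on $S$.
\end{lemma}

\begin{proof}
The scheme $T\times_SS'$ is connected by Zariski's connectedness theorem. Any two of its points are joined by a chain of specializations and generizations. Each step is realized by a refinement of valuations that is trivial on $\kappa_0$. Apply Lemma~\ref{special}(c), and (b) for the node.
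\end{proof}

\section{Covers with clusters}

\begin{nothing}\label{words}
(a) A {\em cluster} consists of two marked points $y_{u,1},y_{u,2}$ for each $1\ne u\in D$ and one further marked point $y$. Suppose that, for a valuation $v$, the cluster lies by itself on a component $P$ with a single node. We say that a cover has {\em label} $a\in H$ at the cluster if $P$ is multiplicative and some connected component of the preimage of $P\smallsetminus\{\text{node}\}$
\begin{itemize}
\item has stabilizer $D\langle a\rangle$,
\item contains a point with monodromy $a$ above $y$, and
\item contains a point with monodromy $u$ above each $y_{u,i}$.
\end{itemize}
Then $P\smallsetminus\{\text{node}\}$ has no bad points.

\smallskip
(b) There are two kinds of {\em letters}. The letter $(a)$, for $a\in H$, stands for a cluster with label $a$. The letter $[g]$, for $g\in G$, stands for a cluster with label $1$ and an additional marked point with monodromy conjugate to $g$. We set $\bc:=(1)$. A {\em word} $W$ is a sequence of at least two letters that begins and ends with letters of the first kind.

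We form $\Mbar$ with the marked points of all letters of $W$. Its special fibre contains the {\em chain stratum}, where the curve is a chain whose $j$-th component carries the points of the $j$-th letter. Node $j$ joins the components $j$ and $j+1$, and $\Delta_j$ denotes the corresponding boundary divisor. In the closure of the chain stratum lies the {\em deep stratum}, where the cluster of every interior letter has split off as a tail.

Choose valuations $v_0,v_1,v_2$, each refining the previous one, centred at the generic points of the special fibre, the chain stratum and the deep stratum. A {\em $W$-cover} is a cover that has the prescribed monodromies and, for $v_2$, the prescribed labels. Let $k(Y)$ be its number of unmarked bad points for $v_0$. By Lemma~\ref{rigid}, these notions depend only on the centres $s_0,s_1,s_2\in S$ of the three valuations. The Galois group is transitive on such triples, because the strata are smooth. So the counts below are independent of all choices.

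\smallskip
(c) Let $Y$ be a $W$-cover. Consider any coarsening of $v_2$ and the smooth model on which the points of a given cluster are distinct. By Lemmas \ref{local}(b) and \ref{special}, this model is multiplicative and no point of the cluster is bad. Moreover, every $u\ne1$ occurs as a residue on $\Ybar$ above the cluster. Indeed, this holds for $v_2$, and $\Ybar$ specializes to a union of the corresponding curves for $v_2$.

\smallskip
(d) In auxiliary arguments we allow a word to have an {\em open end} $x\in H$. This is an extra marked point on the outermost component. It is required not to be bad for $v_1$, and to have monodromy $H$-conjugate to $x$ above the sheets with inertia group $D$. The outermost letter then counts as interior.
\end{nothing}

The next lemma shows that covers with many bad points come in large Galois orbits.

\begin{lemma}\label{cost}
There is a constant $c$, depending only on $G$, with the following property. Let $Y$ be a $W$-cover with a chosen point above a rational unmarked point. Then its orbit under the inertia group of $v_0$ has length divisible by $p^h$, for some $h$ with $k(Y)\le c(h+1)$.
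\end{lemma}

\begin{proof}
Put three marked points at $0,1,\infty$ and call the others $x_i$. Let $\ell$ be the residue field of $v_0$ on the field of definition of the pointed cover. Enlarge $\Lambda$ using the reduced fibre theorem \cite{BLR} and Abhyankar's lemma. Then $\ell$ is the function field of the special fibre of a smooth $\Lambda$-scheme $T$, over which the description in \ref{setup}(c) is valid. Let $h$ be the dimension of the space of differentials of $\ell$ over the field generated by $\FF$ and the $x_i$. Then $p^h$ divides the inseparable degree of this extension, hence the length of the orbit. Let $\omega_\lambda:=d\bar U_\lambda/\bar U_\lambda$, the differential being taken over $\FF$. Thus $\omega_\lambda(\partial/\partial x)=\theta_\lambda$.

\smallskip
{\em Claim:} Let $Z$ be an unmarked prime divisor of $\mathbb A^1\times T_\FF$ that dominates $T_\FF$, and fix a place above $Z$. Then every $\omega_\lambda$ is regular there, as a section of the pulled back cotangent bundle. If $Z$ contains a bad point, then some $\omega_\lambda$ with $\lambda\ne1$ vanishes there.

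Choose \'etale coordinates $t_1,\dots,t_d$ near a general point of $Z$, with $t_1$ defining $Z$. For $\alpha\in\FF^{d-1}$, lifts of the functions $t_i-\alpha_it_1$, $i\ge2$, define a fibration in curves with vertical derivation $\xi_\alpha=\partial_1+\sum\alpha_i\partial_i$. For $\alpha$ outside finitely many proper affine subspaces, $\omega_\lambda(\xi_\alpha)\ne0$ for all $\lambda\ne1$. The geometric generic fibre is then multiplicative, and Lemma~\ref{local}(a) shows that all $\omega_\lambda(\xi_\alpha)$ are regular. This proves the first statement.

If none of the $\omega_\lambda(\xi_\alpha)$ with $\lambda\ne1$ vanishes at the place, then the local group on this fibre is $D$. It is the geometric monodromy group of the residue disc, so it is normal in the full inertia group at the generic point of $Z$. The latter contains the local groups on the original fibre, so $Z$ contains no bad point. Hence, if $Z$ contains a bad point, then for every general $\alpha$ some $\omega_\lambda(\xi_\alpha)$ with $\lambda\ne1$ vanishes. For fixed $\lambda$ this is an affine condition on $\alpha$. So one $\lambda$ works for all $\alpha$, and the claim follows.

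\smallskip
If $W$ has at most $h+3$ letters, then the degree of $\Theta$ is bounded linearly in $h+1$, and we are done by Lemma~\ref{local}(a). Otherwise fix $\lambda\ne1$. By \ref{words}(c) there are $h+1$ points $x_i$ above each of which some $r_\lambda$ is nonzero. By the definition of $h$, some derivation $\partial$ of $\ell$ kills all the other $x_i$ but not all of these. Extend it by $\partial x=0$. The function $\omega_\lambda(\partial)$ has poles only above the $h+1$ chosen points, of order at most $1$, and it has at least one pole. So it is nonzero and has at most $|G|(h+1)$ zeros. By the claim, every unmarked bad point lies below a zero of one of these $|D|-1$ functions.
\end{proof}

We also need to know that bad points do not collide when a long word degenerates.

\begin{lemma}\label{collide}
Given $k$ and $n_0$, there is an integer $m$ with the following property. Let $W$ be a word, possibly with open ends, with at most $n_0$ letters different from $\bc$. Suppose that node $j$ has at least $m$ letters on either side. Let $v$ lie between $v_0$ and $v_1$ and be centred at the generic point of the special fibre of $\Delta_j$. Let $Y$ be a $W$-cover that has at most $k$ unmarked bad points for $v$, the node not being bad. Then specialization is a bijection between the unmarked bad points for $v_0$ and those for $v$.
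\end{lemma}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $G$, $k$ and $n_0$. We treat one side of the node. Choose $x$ so that the node is at $0$, a marked point of the end is at $\infty$, and another marked point is at $1$.

\smallskip
{\em A perturbation.} The functions $\bar U_\lambda$ form a $\Gamma$-invariant element $U\in D\otimes\kappa(\Ybar)^\times$. Let $u_1,\dots,u_r$ be a basis of $D$. Let $\Pi_i$ be a set of points of $\Ybar$ with residue $u_i$. We take all points of $\Pi_1,\dots,\Pi_r$ above distinct clusters with label $1$, and not above $1$ or $\infty$. Suppose that the ground field is valued, and that $\varphi_i$ is a function that reduces to $1$ and has at most simple poles, all in $\Pi_i$. Set
\[ U':=U\cdot\prod_{\sigma\in\Gamma}\sigma\Bigl(\prod_iu_i\otimes\varphi_i\Bigr)\,,\]
and define $\theta'_\lambda$ and $\Theta'$ from $U'$. Each pole of $\varphi_i$ cancels a residue of $U$, and the nearby zero restores it. So $U'$ has the same residues as $U$, at slightly moved marked points.

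In both applications below, the marked points other than $0,1,\infty$ have algebraically independent reductions. So the valuation is trivial on the algebraic closure $\kappa_0$ of the field that they generate after being moved. If $\Theta'$ has no further poles, Lemma~\ref{finite} gives
\begin{equation}\label{pert}
\Theta'\in\kappa_0(x)\,.
\end{equation}
Finally, suppose that the special fibre of the curve is reduced and has bounded arithmetic genus, and let $\mathfrak d$ be an effective Cartier divisor of bounded degree. For large $m$, \ref{words}(c) allows us to put so many points of $\Pi_i$ on each component that
\begin{equation}\label{H1}
H^1(\calO(\Pi_i-\mathfrak d))=0\,.
\end{equation}

{\em Step 1: the number of bad points for $v_0$ is bounded.} Take $\Ybar$ and $U$ for $v$ and extend scalars to $\kappa((\tau))$. The genus is bounded, because $\Ybar$ is branched only at bad points and at boundedly many marked points. Fix a bad point $z$, marked or not. By (\ref{H1}) we can prescribe $\varphi_i\equiv1+\tau\varepsilon_i$ modulo $(x-z)^4$ above $z$, with arbitrary $\varepsilon_i$ of order at least $2$. We also require $\varphi_i\equiv1$ to second order above the other bad points.

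At a point above $z$ with ramification index $e$, every class modulo $e$ contains an integer in $[2e,4e)$ that is prime to $p$. So for each $\lambda\ne1$ there is an inertia-invariant jet whose $\lambda$-component has a derivative of order less than $3$. A general choice of the $\varepsilon_i$ therefore gives $\ord\,\theta'_\lambda<3$ for all $\lambda\ne1$.

The point $z$ is either an unmoved marked point or a zero of $\Theta'$, so it lies in $\kappa_0$ by (\ref{pert}). Reduction modulo $\tau$ is injective on $\kappa_0$ and takes $\Theta'$ to $\Theta$. Hence $\ord_z\Theta=\ord_z\Theta'<3|D|$. Poles of $\Theta$ have order less than $|D|$. By Lemmas \ref{local}(a) and \ref{special}, fewer than $4|D|$ unmarked bad points for $v_0$ specialize to $z$.

\smallskip
{\em Step 2.} Now take $\Ybar$ and $U$ for $v_0$, over the completion of its residue field at $v$. No bad point specializes to the node. So for $\rho$ close to $1$, the cover $\Ybar$ is a union of Kummer covers $s^e=x$ over $\rho\le|x|<1$. Replace its part over $|x|\le\rho$ by the corresponding discs. This gives an algebraic $\Gamma$-cover of the line. Its normalized model has reduced special fibre, of bounded arithmetic genus by Step~1. Let $\mathfrak d$ be twice the pullback of the unmarked bad points on our side.

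Since $\Gamma$ is a $p'$-group, $U$ is the norm of an element $\prod_iu_i\otimes f_i$. For suitable $\rho$, on each circle above $|x|=\rho$ the function $f_i$ is a monomial in $s$ times $1+\beta_i$, with $|\beta_i|<1$. Write $[\,\cdot\,]_-$ for the principal part of a Laurent series on these circles. By (\ref{H1}) there is a linear map $\mathcal L$ that assigns to a principal part a function over $|x|\ge\rho$ with this principal part. This function has at most simple poles in $\Pi_i$, vanishes on $\mathfrak d$, and has no larger norm as a section of $\calO(\Pi_i)$. The equation
\[ \varepsilon_i=-\mathcal L\bigl([\beta_i+\varepsilon_i\beta_i]_-\bigr)\]
has a solution of norm less than $1$, by the contraction principle. With $\varphi_i:=1+\varepsilon_i$, the function $\varphi_i(1+\beta_i)$ extends to a unit on the discs.

Thus $U'$ extends to the new cover, where it is algebraic by rigid GAGA. The function $\Theta'$ has poles only at $0$ and at the marked points of our side, some of them moved. It still vanishes at the unmarked bad points of our side. By (\ref{pert}) these points lie in $\kappa_0$, as do the unmoved marked points. So all of them have distinct reductions. The moved marked points are not bad for $v$, by \ref{words}(c). The lemma now follows from Lemma~\ref{special}(b).
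\end{proof}

\section{A deformation of the class algebra}

\begin{nothing}\label{counts}
(a) For a word $W$ we set
\[ Z(W):=\sum_{W\text{-covers }Y}\frac{w^{k(Y)}}{|\mathrm{Aut}(Y)|}\ \in\ \QQ[w]\,.\]
The inertia group of $v_0$ fixes $v_1$ and $v_2$, so it preserves the set of $W$-covers and the function $k$. By Lemma~\ref{cost}, the coefficient of $w^k$ tends to $0$ in $\QQ_p$ as $k\to\infty$, {\em uniformly in $W$}. So every coefficientwise limit of such polynomials is a limit in the Tate algebra $\calA:=\QQ_p\langle w\rangle$, and can be evaluated at $w=1$.

\smallskip
(b) Choose a valuation $v$ between $v_0$ and $v_1$ centred at the generic point of the special fibre of $\Delta_j$. Let $\xi\xi'=t$ be an equation of the node, where $\xi$ is a coordinate on the right component. Give an unmarked bad point $z$ for $v_0$ the value $1$ if it specializes to the left of the node, $0$ if it specializes to the right, and $v(\xi(z))/v(t)$ if it specializes to the node. The sum of these values is the {\em left mass} of $Y$ at node $j$. The {\em right mass} is $k(Y)$ minus the left mass.

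Let $Z_j(W)$ be defined like $Z(W)$, with each term multiplied by the left mass. We also denote it by writing a {\em marker} $\bullet$ at node $j$ of $W$.
\end{nothing}

\begin{lemma}\label{ends}
{\rm (a)} To each letter $l$ belongs an element $\zeta_l\in Z(\ZZ G)$ such that $Z(W)(1)=\langle\prod_l\zeta_l,1\rangle_G$, the product being over the letters of $W$. The element $\zeta_{[g]}$ is $\zeta_\bc$ times the class sum of $g$, and $\zeta_\bc b$ is a unit of $Z(\calO Gb)$.

\smallskip
{\rm (b)} If $W=(a_1)\cdots(a_n)$, then $Z(W)(0)=\langle\prod_i\eta_{a_i},1\rangle_H$. Here $\eta_a$ is a positive multiple of the class sum of $a$ in $H$, and $\eta_1=|E|$.
\end{lemma}

In this lemma, products and the element $1$ are those of the group algebra.

\bigskip
\begin{proof}
(a) The labels depend only on $s_2$. So we can test them with a valuation that opens all nodes in characteristic $0$. A label then becomes a condition on the tuple of monodromies of the cluster, invariant under conjugation. Let $\zeta_{(a)}$ be the sum of the products of all tuples with label $a$. The formula follows from \ref{setup}(e).

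The Brauer homomorphism at $D$ retains only the tuples in $C_G(D)$. Those with label $1$ lie in $D$. They are the $|E|$ conjugates under $H$ of the tuple that assigns $u$ to $y_{u,i}$ and $1$ to $y$. This tuple does define a multiplicative cover, since every $\theta_\lambda$ with $\lambda\ne1$ has a pole. Its product is $1$. Hence $\mathrm{br}_D(\zeta_\bc)=|E|\ne0$, and $\zeta_\bc b$ is a unit.

\smallskip
(b) A $W$-cover with $k(Y)=0$ has no bad points at all. The components whose sheets have inertia group $D$ therefore form an $H$-cover that induces $Y$. Conversely, a cover induced from $H$ has no bad points. Now argue as in (a). Tuples in $H$ with label $a$ exist. Up to conjugation their products lie in $a[D,a]$, which consists of conjugates of $a$.
\end{proof}

A {\em half word} is a sequence of letters that begins with some $(a)$. We write $B^*$ for the reverse of a half word $B$. The symbol $\be$ in a word stands for $\bc^{n!}$, followed by the coefficientwise $p$-adic limit $n\to\infty$.

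\begin{proposition}\label{cut}
These limits exist, also for several symbols $\be$ and with a marker, and $\be\be$ can be replaced by $\be$. Let $a,a'$ run through representatives of the classes of $H$. The matrix $\mathbf P:=\bigl(Z((a)\,\be\,(a'))\bigr)$ is invertible over $\QQ_p[[w]]$, and
\begin{equation}\label{rule}
Z(A\,\be\,B^*)=\sum_{a,a'}Z(A\,\be\,(a))\ (\mathbf P^{-1})_{a,a'}\ Z((a')\,\be\,B^*)
\end{equation}
for all half words $A$ and $B$. These may contain $\be$, and $A$ may contain a marker.
\end{proposition}

\begin{proof}
Fix $k$ and work modulo $w^{k+1}$. Let $m$ be given by Lemma~\ref{collide} for the words in question.

\smallskip
{\em Step 1.} Suppose that node $j$ of a word $W_1W_2$ separates $W_1$ from $W_2$ and has at least $m$ letters on either side. We claim that the covers for which this node is not bad for $v_1$ contribute
\begin{equation}\label{glue}
\sum_x Z(W_1\,x)\,|C_H(x)|\,Z(x^{-1}\,W_2)\,,
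\end{equation}
where $x$ runs through representatives of the classes of $H$, used as open ends. The same holds with a marker in $W_1$, and with conditions on the badness of other nodes.

Choose $v$ as in Lemma~\ref{collide}, with centre $s\in S$. There is also a valuation centred at $s$ that opens node $j$ in characteristic $0$. Continue both by the same valuations of an algebraic closure of the residue field of $s$. By Lemma~\ref{rigid}, they give the same reduction data and the same conditions at $s_1$ and $s_2$. By Lemma~\ref{collide}, the exponent $k(Y)$ is the sum of the exponents of the two sides, as soon as either $k(Y)$ or this sum is at most $k$. The node is not bad exactly if it is not bad on either side and the gluing matches the sheets with inertia group $D$. Such gluings form a torsor under $C_H(x)$. This proves (\ref{glue}) without a marker.

For a marker at a node $i<j$, we must check that the total mass may be computed by degenerating node $j$ first and node $i$ afterwards. The bad points for $v_1$ form a finite set that depends only on $s_1$. So, once we fix a point above $s_1$ on the normalization of the component belonging to $s_0$, each bad point for $v_0$ has a specialization that is independent of the valuation. Let $\xi\xi'=t$ be an equation of node $i$. Multiply the $\xi(z)$ over the bad points specializing to that node, and over all covers with given $k(Y)$ and given conditions, with exponents $|G|/|\mathrm{Aut}(Y)|$. The product is integral and divides a power of $t$. By Galois invariance, a power of it lies in the strict henselization of the special fibre of $\Mbar$ at the chain stratum. So that power is a unit times a power of $t$. The exponent can be computed with either order of degeneration, as required.

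\smallskip
{\em Step 2.} Apply (\ref{glue}) to $A\,\bc^{mn}B^*$ at all those nodes between consecutive blocks $\bc^m$ that are not bad. By Lemma~\ref{special}(b), at most $k$ nodes are bad. Let $\mathbf I_i$ be the matrix that counts covers for $i$ blocks with open ends and with all inner block nodes bad, including the factor $|C_H(x)|$. Then $w^{i-1}$ divides $\mathbf I_i$, and $\mathbf I_1\equiv|E|^m$ modulo $w$, as in Lemma~\ref{ends}(b).

By successive approximation there is a matrix $\mathbf R\equiv|E|^m$ modulo $w$ with $\sum_i\mathbf I_i\mathbf R^{-i}=1$. Division of polynomials in a variable $T$ gives
\[ 1-\sum_i\mathbf I_iT^i=\mathbf U(T)(1-\mathbf RT)\,,\qquad \mathbf U(T)\equiv1\pmod w\,.\]
As $w$ is nilpotent, $\mathbf U(T)^{-1}$ is a polynomial. So for large $n$, the coefficient of $T^n$ in $(1-\sum\mathbf I_iT^i)^{-1}$ is $\mathbf R^n$ times a constant matrix. Summing over the finitely many positions of the first and the last cut, we obtain
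\[ Z(A\,\bc^{mn}B^*)\equiv\mathbf l(A)\,\mathbf R^n\,\mathbf r(B)\]
for large $n$, with a row $\mathbf l(A)$ and a column $\mathbf r(B)$ of length $|\Irr(H)|$.

The matrix $\mathbf R$ is a $p$-adic unit plus a nilpotent matrix. Hence $\mathbf R^n\to1$ as $n\to0$ in $\hat\ZZ$, and $Z(A\,\be\,B^*)\equiv\mathbf l(A)\mathbf r(B)$. Words with open ends and several stretches $\bc^{mn}$ are treated in the same way. A marker to the right of a stretch is first converted into a right mass by means of $w\,d/dw$. Finally, $\mathbf P$ is invertible modulo $w$ by Lemma~\ref{ends}(b). So the rows $\mathbf l((a))$ form a basis, as do the columns $\mathbf r((a'))$, and (\ref{rule}) follows.
\end{proof}

The {\em mass of the $i$-th letter} is the left mass at node $i$ minus the left mass at node $i-1$. The next lemma says that its total does not depend on where the letter stands.

\begin{lemma}\label{exchange}
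Let $W$ be a word without open ends, and let $W'$ arise from $W$ by interchanging the interior letters $i$ and $i+1$. Then $Z(W)=Z(W')$, $Z_j(W)=Z_j(W')$ for $j\ne i$, and
\[ Z_i(W)+Z_i(W')=Z_{i-1}(W)+Z_{i+1}(W)\,.\]
\end{lemma}

\begin{proof}
Consider the stratum on which the two letters, with their clusters split off, are attached to a single component with four nodes. All other letters remain on their own components of the chain. Forgetting points maps $\Mbar$ to the product of the moduli spaces of the components other than the one with four nodes. Change the base to the strict henselization of this product at the generic point of its special fibre, and form $S$ accordingly. The stratum becomes a complete curve $\Sigma\cong\Mbar_{0,4}$ over a separably closed field. Fix a valuation of this field that splits off the clusters of the other interior letters.

Let $T$ be a connected component of the preimage of $\Sigma$ in $S$. Its specialization under the fixed valuation is again connected. By Lemma~\ref{rigid}, all labels are constant along that specialization. The quotient of $S$ by the stabilizer of $T$ is \'etale over $\Mbar$ along the image of $T$, and this image is a copy of $\Sigma$. So a unique component $\Xi$ of the special fibre of the quotient meets $\Sigma$. We can therefore use the same $s_0$ for $W$ and $W'$, and then the $W$-covers are the $W'$-covers. This gives $Z(W)=Z(W')$.

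Let $x$ be the coordinate that is $0$ and $\infty$ at the points $y$ of the first and the last cluster, and is $1$ at another point of the first cluster. For fixed $k$ set
\[ \Psi:=\prod_{k(Y)=k}\ \prod_z x(z)^{|G|/|\mathrm{Aut}(Y)|}\,,\]
where $Y$ runs through the $W$-covers and $z$ through their unmarked bad points for $v_0$. By Galois invariance, a $p$-power of $\Psi$ is a rational function on $\Xi$. No bad point specializes to the affine part of either end component. Hence $\Psi$ has order $0$ along every prime divisor that meets $\Sigma$, except for the boundary divisors that separate the two ends. Along such a divisor its order is $-|G|$ times the total right mass.

These boundary divisors are the $\Delta_j$ with $j\ne i$, which are the same for $W$ and $W'$, and the two divisors $\Delta_i$ and $\Delta_i'$. This proves the second statement. The last two divisors have degree $1$ on $\Sigma$. The divisors $\Delta_{i-1}$ and $\Delta_{i+1}$ have degree $-1$, since their normal bundles restrict to tangent lines at marked points of $\Mbar_{0,4}$. The others have degree $0$. The third statement says that the principal divisor of $\Psi$ has degree $0$ on $\Sigma$.
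\end{proof}

\begin{nothing}\label{space}
Let $\calK\subset\QQ_p((w))$ be the field of fractions of $\calA$. Let $V$ be the $\calK$-span of the half words without marker, modulo the radical of the symmetric form
\[ \langle A,B\rangle:=Z(A\,\be\,B^*)\ \in\ \calA\,.\]
By (\ref{rule}), the half words $(a)$ form a basis of $V$, so $\dim V=|\Irr(H)|$. A letter $l$ acts on $V$ by $A\mapsto A\,\be\,l$. These operators are self-adjoint, and they commute by Lemma~\ref{exchange}.

Let $\hat V$ be the free $\QQ_p[[w]]$-module on the $(a)$. By (\ref{rule}), every half word, with or without a marker, defines an element of $\hat V$. By Lemma~\ref{ends}(b), the map $(a)\mapsto\eta_a$ is an isometry $\hat V/w\hat V\to Z(\QQ_pH)$, under which the letter $(a)$ acts as multiplication by $\eta_a$.

Set $\nabla A:=A\,\be\,\bullet$. Since left and right mass add up to $k(Y)$,
\[ \langle\nabla A,B\rangle+\langle A,\nabla B\rangle=w\frac d{dw}\langle A,B\rangle\,.\]
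Hence $\nabla$ is a well-defined connection on $\hat V$ along $w\,d/dw$, compatible with the form. Its image lies in $w\hat V$, because a cover without unmarked bad points has no mass. So every $f\in Z(\QQ_pH)$ has a unique horizontal lift $\tau(f)\in\hat V$, and $\tau$ preserves the forms. We extend $\tau$ linearly to $\CF(H)$.
\end{nothing}

\begin{proposition}\label{flat}
The vectors $\tau(\psi)$, $\psi\in\Irr(H)$, form an orthonormal basis of common eigenvectors of all letters. The common eigenspaces have dimension one.
\end{proposition}

\begin{proof}
By Lemma~\ref{exchange}, all letters of a stretch $\bc^{n!}$ have the same total mass. Each coefficient of this total stays bounded as $n\to\infty$, by Proposition~\ref{cut}. So the mass of the whole stretch tends to $0$. In other words, {\em a marker can be moved across $\be$}.

It follows that $[\nabla,l]$ is the operator that appends the letter $l$ weighted by its own mass. By Lemma~\ref{exchange}, it commutes with every letter.

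Choose a $\bar\QQ_p$-linear combination $z$ of letters $(a)$ with distinct eigenvalues modulo $w$. Its eigenprojections $e_\psi$ have rank one, reduce to the primitive central idempotents of $H$, and commute with all letters. Each $e_\psi$ is a polynomial in $z$ with scalar coefficients, so $[\nabla,e_\psi]$ commutes with $e_\psi$. Differentiating $e_\psi^2=e_\psi$ now gives $[\nabla,e_\psi]=0$. Thus $\tau(\psi)$ spans the image of $e_\psi$.
\end{proof}

\section{Proof of Theorem B}\label{sec B}

\begin{nothing}
Fix an algebraic closure of $\QQ_p((w))$, and let $\bar\calK$ be the algebraic closure of $\calK$ in it. Fix a place of $\bar\calK$ with values in $\bar\QQ_p$ that is the identity on $\bar\QQ_p$ and extends evaluation at $w=1$. We use the same choices for all groups.

The sequence $\zeta_\bc^{n!}$ converges to a central idempotent $\varepsilon$, and $\varepsilon b=b$ by Lemma~\ref{ends}(a). By the same lemma, the matrix of all $\langle A,B\rangle$ has rank $|\Irr(G,\varepsilon)|$ at $w=1$. This rank is at most $\dim V=|\Irr(H)|$. On the other hand, $\Irr(G,b)$ is the set of irreducible characters of $p'$-degree by \cite{KM}, and all irreducible characters of $H$ have $p'$-degree by It\^o's theorem. So the McKay theorem \cite{CS} gives $|\Irr(G,b)|=|\Irr(H)|$. Hence $\varepsilon=b$, and the rank does not drop at $w=1$.

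Consequently the half words span a unimodular lattice in $\bar\calK\otimes V$ over the valuation ring of our place. Its reduction is $\CF(G,b)$, on which a letter $l$ acts as multiplication by the central element $\zeta_l$. The letters $[g]$ separate the irreducible characters. So the lattice is the orthogonal sum of common eigenlattices of rank one.

By Proposition~\ref{flat}, the vector $\tau(\psi)$ has norm $1$ and spans a common eigenspace. It therefore lies in $\bar\calK\otimes V$ and generates one of these eigenlattices. Its reduction is $\pm\chi$ for some $\chi\in\Irr(G,b)$. We define $I_G(f)$ to be the reduction of $\tau(f)$.

If $G=H$, there are no bad points, all counts are constant in $w$, and $I_G$ is the identity. This proves part (a) of Theorem~B.
\end{nothing}

For the other parts we consider a homomorphism $\phi\colon G'\to G$ and the characteristic function $c$ of a union of classes of $G'$, of one of two types:

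\smallskip
(I) $\phi$ is the inclusion of $C_G(u)$, where $1\ne u\in D$, and $c(g)=1$ if and only if $g_p=u$;

\smallskip
(II) $\phi$ is as in Theorem~B(c), and $c$ factors through $G'/O^{p'}(G')$.

\smallskip\noindent
Primes indicate objects that belong to $G'$.

\begin{lemma}\label{mixed}
For $f'\in\CF(H')$ and $f\in\CF(H)$ one has, with pointwise products,
\[ \langle c\,f',\,f\circ\phi\rangle_{H'}=\langle c\,I_{G'}(f'),\,I_G(f)\circ\phi\rangle_{G'}\,.\]
\end{lemma}

\begin{proof}
Call a half word {\em simple} if it is $(a)$ or $\bc\,[g]$. The simple half words span $\hat V$, and they span the lattice at $w=1$. Let $A$ be simple for $G'$ and $B$ simple for $G$, and consider the mixed word $A\,\bc^n\,|\,\bc^{n'}B^*$. Open the node at the bar in characteristic $0$. We count $G$-covers together with a lift of the left part to a $G'$-cover, subject to three conditions: the lift satisfies the conditions of $A\,\bc^n$, the right part satisfies those of $\bc^{n'}B^*$, and $c$ takes the value $1$ on the monodromy at the bar. Weights and markers are as before. We check that Section~4 applies to these counts.

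\smallskip
In type (II), the quotient of the right part by $O^{p'}(G)$ is branched at no more than one point besides the node. So the lift extends uniquely to the whole curve, and the value of $c$ is determined by $A$. We are thus counting $G'$-covers with prescribed labels, those on the right being labels of the induced $G$-cover. Lemma~\ref{rigid} applies to these conditions as before.

In type (I), Lemma~\ref{local}(b) shows that the $p$-part of the monodromy at the bar is the residue there. It also shows that the local groups on both sides of the node centralize it. So the lift exists if and only if the connected component of the left part through a point of residue $u$ has its stabilizer in $C_G(u)$. The lift then consists of these components. Whether or not we include the preimage of the node in the left part makes no difference. Therefore the existence of the lift, and the set of marked points of $Y$ that belong to it, can be read from the reduction data for $v_1$ of {\em either} component adjacent to the bar.

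In both types, the conditions depend only on $s_1$ and $s_2$. So \ref{counts}(a) applies. The proof of Proposition~\ref{cut} applies on each side of the bar, with $H'$ on the left and $H$ on the right. When two letters on the same side are interchanged, one of the components adjacent to the bar stays fixed. So the conditions are constant along $T$ in the proof of Lemma~\ref{exchange}, and that lemma applies too.

\smallskip
It follows from (\ref{rule}) that $\beta(A,B):=Z(A\,\be\,|\,\be\,B^*)$ defines a bilinear form on $V'\times V$. A marker at the bar can be moved across either $\be$, so
\[ \beta(\nabla A,B)+\beta(A,\nabla B)=w\frac d{dw}\beta(A,B)\,.\]
Hence $\beta(\tau'(f'),\tau(f))$ is constant. Counting tuples as in Lemma~\ref{ends} shows that its value at $w=0$ is the left side of the asserted equation and that its value at our place is the right side.
\end{proof}

\begin{proof}{\em of Theorem B.}\quad
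Both types are preserved when $c(g)$ is replaced by $c(g^{-1})$. Lemma~\ref{mixed} therefore says that $I_{G'}(c\cdot(f\circ\phi))$ is the $b_{G'}$-component of $c\cdot(I_G(f)\circ\phi)$. The latter function already belongs to $b_{G'}$. In type (II), this holds because $b$ lies in the group algebra of $O^{p'}(G)$ and corresponds to $b_{G'}$. In type (I), it follows from Brauer's second main theorem, since $D$ is abelian. Thus
\[ I_{G'}(c\cdot(f\circ\phi))=c\cdot(I_G(f)\circ\phi)\,.\]
Type (II) gives (c) and (d). Type (I), applied to $G$ and to $C_G(u)$, gives the formula in (b). It also shows that the values of $I_G(f)$ on the section of $u\ne1$ depend only on the values of $f$ on that section.

It remains to see that $I_G$ commutes with the projection onto that section. Restriction and multiplication by $c$ identify the functions in $\CF(H)$ and $\CF(G,b)$ supported on the section of $u$ with those in $\CF(H')$ and $\CF(G',b_{G'})$. These identifications are isometric for the usual positive definite inner product, and so are $I_G$ and $I_{G'}$. So if $f$ is supported on the section of $u$, then the part of $I_G(f)$ on that section already has the norm of $f$. Hence $I_G(f)$ is supported there. This proves the assertion for $u\ne1$, and the case $u=1$ follows by subtraction.
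\end{proof}

\section{Proof of Theorem A}\label{sec A}

We use the following result, \cite[Theorem A and Corollary 3.5]{BC}. For a finite group $L$, sending a virtual $p$-permutation $\calO L$-module to the characters $\chi_P$ of its Brauer constructions is injective. The image consists of the conjugation invariant tuples of virtual characters $\chi_P$ of $N_L(P)/P$, indexed by the $p$-subgroups $P$, such that
\begin{equation}\label{coh}
\chi_P(x)=\chi_{P\langle x_p\rangle}(x)\quad\text{for all }x\in N_L(P)\,.
\end{equation}
If the tuple is supported on a family closed under conjugation and subgroups, then the vertices of the virtual module lie in that family.

\begin{lemma}\label{blocks}
Let $\psi\in\Irr(H)$ and $\chi=\pm I_G(\psi)\in\Irr(G)$. Then $\chi$ and $\psi$ lie over the same character of $D\cap Z(G)$, and their blocks are Brauer correspondents.
\end{lemma}

\begin{proof}
We use induction on $|G|$. If $G=H$, then $\chi=\psi$. Otherwise choose $u\in D$ that is not central in $G$. Since $\psi(1)$ is prime to $p$, we have $\psi(u)\ne0$. By Theorem~B(b), the restriction of $\chi$ to the section of $u$ in $C_G(u)$ is nonzero and agrees with that of $\pm I_{C_G(u)}(\res\,\psi)$. The first claim now follows from the induction hypothesis for $C_G(u)$, on comparing the values at $us$ and $uzs$ for $z\in D\cap Z(G)$. The second follows from the induction hypothesis and Brauer's second main theorem.
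\end{proof}

Let $\mu_G:=\sum_{\psi\in\Irr(H)}I_G(\psi)\times\bar\psi$, a virtual character of $G\times H$. For $Q\le D$ set $G_Q:=C_G(Q)$, $H_Q:=C_H(Q)$ and
\[ N_Q:=N_{G\times H}(\Delta Q)=\{(g,h)\in N_G(Q)\times N_H(Q)\mid gG_Q=hG_Q\}\,,\]
where $\Delta Q$ is the diagonal copy of $Q$. For $(g,h)\in N_Q$ define
\[ \nu_Q(g,h):=\frac{\mu_{G_Q\langle g\rangle}(g,h)}{|G_Q\langle g\rangle:G_Q|}\,.\]

\begin{lemma}\label{nu}
The function $\nu_Q$ is a virtual character of $N_Q/\Delta Q$. It is a signed sum of characters, each induced from an extension to its stabilizer of an irreducible constituent of $\mu_{G_Q}$. There is one summand for each orbit of constituents.
\end{lemma}

\begin{proof}
Let $\psi\in\Irr(H_Q)$ and write $I_{G_Q}(\psi)=\epsilon\chi$ with a sign $\epsilon$ and $\chi\in\Irr(G_Q)$. By Theorem~B(c), $\psi$ and $\chi$ have the same stabilizer $A$ in the $p'$-group $N_H(Q)/H_Q=N_G(Q)/G_Q$.

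Let $(g,h)\in N_Q$ map into $A$, and extend $\psi$ to a character $\tilde\psi$ of $H_Q\langle h\rangle$. Then $\tilde\chi:=\epsilon I_{G_Q\langle g\rangle}(\tilde\psi)$ extends $\chi$, by Theorem~B(c). By Theorem~B(d), the number
\[ \vartheta_\psi(g,h):=\tilde\chi(g)\,\tilde\psi(h^{-1})\]
does not depend on the choice of $\tilde\psi$.

To see that $\vartheta_\psi$ is a character, choose a central $p'$-extension $\hat A$ of $A$ such that $\psi$ extends to a character $\hat\psi$ of the pullback $N_H(Q)_\psi\times_A\hat A$. Applying Theorem~B to $N_G(Q)_\chi\times_A\hat A$ gives an extension $\hat\chi$ of $\chi$. By parts (c) and (d), the inflation of $\vartheta_\psi$ is the restriction of $\hat\chi\times\overline{\hat\psi}$ to the fibre product over $\hat A$. So $\vartheta_\psi$ is a character extending $\chi\times\bar\psi$.

Now let $(g,h)\in N_Q$ be arbitrary. The irreducible characters of $H_Q\langle h\rangle$ that do not restrict irreducibly to $H_Q$ vanish at $h$. Each $h$-stable $\psi$ has $|G_Q\langle g\rangle:G_Q|$ extensions. Hence $\nu_Q(g,h)=\sum\epsilon\,\vartheta_\psi(g,h)$, summed over the $h$-stable $\psi$. This is the asserted sum of induced characters. By Lemma~\ref{blocks}, $\Delta Q$ lies in the kernel of each summand.
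\end{proof}

\begin{proof}{\em of Theorem A.}\quad
Define a tuple for $G\times H$ by $\chi_{\Delta Q}:=\nu_Q$ for $Q\le D$, by conjugation for the conjugates of these subgroups, and by $0$ otherwise. This is consistent by Theorem~B(c), since $H$ controls fusion in $D$.

\smallskip
We verify (\ref{coh}), which is only in question for $P=\Delta Q$. Let $x\in N_Q$ have $p$-part $(u,u')$ and $p'$-part $(s,t)$. Then $u\in G_Q$ and $u'\in D$. After conjugation in $G_Q$ we may assume that $u\in D$. Set $L:=G_Q\langle s\rangle$, so that $N_L(D)=H_Q\langle t\rangle$. Since $t$ centralizes $u'$, the elements $u$ and $u'$ are conjugate in $N_L(D)$ if and only if they are conjugate in $H_Q$.

Suppose that they are not conjugate. Then $\mu_L(x)=0$ by Theorem~B(b). As $H_Q$ controls fusion in $G_Q$, the group $\Delta Q\langle x_p\rangle$ is not conjugate to a subgroup of $\Delta D$. So both sides of (\ref{coh}) vanish.

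Otherwise we may assume that $u=u'$. Set $Q':=Q\langle u\rangle$. Then $C_L(u)=G_{Q'}\langle s\rangle$ and $|C_L(u):G_{Q'}|=|L:G_Q|$. Theorem~B(b) gives $\mu_L(x)=\mu_{C_L(u)}(x)$, that is, $\nu_Q(x)=\nu_{Q'}(x)$.

\smallskip
So the tuple comes from a virtual $p$-permutation module $\gamma$ whose vertices are conjugate to subgroups of $\Delta D$. By Theorem~B(c), $\gamma$ is invariant under the automorphisms of $G$ that stabilize $D$. By Lemma~\ref{blocks} for the groups $G_Q$, each $\nu_Q$ involves only pairs of corresponding blocks. Hence so does $\gamma$. In particular, $\gamma$ is a virtual $(\calO Gb,\calO H)$-bimodule.

It remains to compute $\gamma^\circ\cdot\gamma$ and $\gamma\cdot\gamma^\circ$. Since $H$ controls fusion, both have vertices conjugate to subgroups of $\Delta D$. For the same reason, the formula for the Brauer construction of a tensor product (see \cite[Section 4]{Ri} and \cite[Section 7]{BP}) has a single term:
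\[ (\gamma^\circ\cdot_G\gamma)(\Delta Q)=\gamma(\Delta Q)^\circ\cdot_{G_Q}\gamma(\Delta Q)\,.\]
Here $(h,h')\in N_{H\times H}(\Delta Q)$ acts through $(g,h)$ and $(g,h')$, for any $g\in hG_Q$.

By Lemma~\ref{nu}, the character $\nu_Q$ is afforded, up to the signs of its summands, by a module $U$ whose restriction to $G_Q\times H_Q$ has character $\sum_\psi\chi\times\bar\psi$. The characters $\chi$ are distinct, so the signs cancel, and the right side has the character of $\mathrm{End}_{KG_Q}(U)$. The action of $H_Q$ on $U$ identifies this module equivariantly with $KH_Q$. So $\gamma^\circ\cdot\gamma$ and $[\calO H]$ have the same tuple, and they are equal.

In the same way, $(\gamma\cdot\gamma^\circ)(\Delta Q)$ has the character of $\mathrm{End}_{KH_Q}(U)=KG_Qb_{G_Q}$. As $b_{G_Q}$ lifts $\mathrm{br}_Q(b)$, we obtain $\gamma\cdot\gamma^\circ=[\calO Gb]$.
\end{proof}

\section{Examples}\label{sec ex}

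Theorem~A classifies the principal blocks in question up to $p$-permutation equivalence.

\begin{corollary}
The principal blocks of two finite groups with elementary abelian Sylow $p$-subgroups are $p$-permutation equivalent if and only if the groups have isomorphic $p$-fusion systems.
\end{corollary}

\begin{proof}
The principal block of $\calO H$ is $\calO[H/O_{p'}(H)]\cong\calO[D\rtimes E]$, and $D\rtimes E$ is determined by the fusion system. So the condition is sufficient by Theorem~A. It is necessary by \cite[Theorem 11.2]{BP}.
\end{proof}

\begin{corollary}
If $p^3$ does not divide the order of a finite group, then every $p$-block of that group is $p$-permutation equivalent to its Brauer correspondent.
\end{corollary}

\begin{proof}
A defect group is either cyclic or an elementary abelian Sylow subgroup. The first case follows from \cite{Ro} and \cite{BX}, and the second from Theorem~A.
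\end{proof}

\end{document}
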